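# Finite-State Approximations to Finite-Horizon Bayesian Bernoulli Bandits: A Polynomial-Time Approximation Scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Bayesian multi-armed bandit with $n$ Bernoulli arms, arbitrary independent priors, and a horizon of $T$ pulls. The best polynomial-time guarantee known to us for this problem is a fraction $1/2-\varepsilon$ of the Bayes-optimal reward. We prove that a policy earning a fraction $1-\varepsilon$ can be computed in time $f(\varepsilon)$ times a fixed polynomial in the input size. We first show that some nearly optimal policy works on only two, widely separated, time scales. The long scale is quantized into a finite-state model, and the short scale is described by a linear program. Lagrangian duality bounds the optimal value by the value of this model. A tightening of the constraints turns the solution of the model into a policy that never exceeds the horizon.

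## I. Introduction

Allocating a fixed number of trials among Bernoulli populations with unknown success probabilities is one of the oldest problems of sequential decision theory [2]–[4]. With geometric discounting, an index rule is optimal [5]. With a finite horizon the index theorem fails, and the dynamic program has exponentially many states in the number of arms. Asymptotic results such as [6] apply when the horizon grows and the arms are fixed. They do not cover problems in which there are too many arms to learn them all.

The usual way to obtain a guarantee for all instances is to impose the horizon only in expectation. This gives a constrained Markov decision process that decomposes over the arms [7]. However, its value can be almost twice the true value. Our goal is to build a finite model that is still tractable and whose error is arbitrarily small.

### A. Relevant Literature and Contributions

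Constant-factor algorithms for this problem and its relatives were developed in [8]–[11]. The best ratio that we know of is $1/2-\varepsilon$, due to Guha and Munagala [12]; see also Ma [13]. No comparison with the expected-horizon relaxation can improve on $1/2$. Indeed, take $T$ arms, each of which always succeeds with probability $p$ and always fails otherwise. As $p\to0$, the relaxation earns about $pT^2$ and the best policy earns about $pT(T+1)/2$.

Approximation schemes are known for stochastic knapsack with enlarged capacity and for related stochastic dynamic programs [14]–[16]. In those models an item that has been left is not resumed. A bandit policy may keep any number of partly explored arms in reserve and return to them.

We prove that the Bernoulli bandit has an efficient polynomial-time approximation scheme. The benchmark is the best fully adaptive policy, the priors are unrestricted, and the horizon is not enlarged. To our knowledge, the existence of any polynomial-time approximation scheme was open.

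The method comes from Saldi's treatment of constrained Markov decision processes [1]. There, the state is quantized, values are compared through Lagrange multipliers in a compact set, and the finite model is solved with tightened constraints so that its solution is feasible in the original model. Here the joint state has unbounded dimension and cannot be quantized directly. The new ingredients are the reduction to two time scales and a concentration argument, based on the dual Bellman functions, that removes the interaction between arms on the short scale.

Several other tools are borrowed. Lemma 1 is a rounding argument in the style of [8], [9]. Enumeration of bounded decision trees, combined with Poisson approximation, is used in [14]–[16]. Exact dynamic programs are combined with expectation constraints in [17]. Our quantizer is an approximate bisimulation in the sense of [18]. The product argument in Appendix B is familiar from direct product theorems for decision trees [19].

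The function $f$ that we obtain grows extremely fast. The result settles polynomial-time approximability to any fixed accuracy, but it does not give a practical algorithm.

Section II states the problem and the main theorem. Section III gives the reduction to two time scales. Section IV constructs the finite-state model. Section V proves the approximation of the value and of the policy. Section VI concludes.

**Notation.** We write $\langle\cdot,\cdot\rangle$ for the inner product and $\|Z\|_2=(\mathbb EZ^2)^{1/2}$. The symbol $O(\cdot)$ hides absolute constants only. A unit fraction is the reciprocal of a positive integer.

## II. Finite-Horizon Bernoulli Bandits

There are $n$ arms with independent parameters $\theta_i\in[0,1]$, drawn from known priors. Given the parameters, pulls are independent, and a pull of arm $i$ succeeds with probability $\theta_i$. We regard the outcomes of each arm as drawn in advance, so that different policies can be run on the same outcomes.

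The *state* $s=(i,a,b)$ of arm $i$ records $a$ successes and $b$ failures, and its *depth* is $a+b$. Let $m(s)$ be the posterior mean of $\theta_i$. Only states of positive probability are considered. A policy makes at most $T$ pulls, adaptively and possibly at random. Let $V(\pi)$ be its expected number of successes and $V^*=\sup_\pi V(\pi)$. We may suppose that $V^*>0$.

**Assumption 1.** The input lists the rational numbers $m(s)$ for all states of depth at most $T$.

**Example 1.** For Beta priors or finitely supported priors with rational data, this list can be computed in time polynomial in $T$ and in the description of the priors.

**Theorem 1.** *There are a computable function $f$ and a deterministic algorithm with the following property. Given an instance and a rational $\varepsilon>0$, the algorithm runs in time $f(\varepsilon)\cdot(\text{input size})^{O(1)}$ and outputs a randomized policy $\pi$ with*
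$$V(\pi)\ge(1-\varepsilon)V^*.$$
*The policy can be executed within the same time bound, using coins of rational bias.*

A *local rule* is a randomized stopping rule for a single arm. Any policy induces a local rule for arm $i$, obtained by simulating the other arms. This preserves the joint law of $\theta_i$ and the observations of arm $i$.

Let $U$ be the largest expected number of successes of a family of local rules with at most $T$ pulls per arm and at most $T$ expected pulls in total. It is the value of a polynomial-size linear program over occupation measures, and $V^*\le U$. Put $\rho=U/T$.

**Lemma 1.** *Let $C=136$. If an adaptive experiment makes at most $2T$ pulls in expectation and then selects a set $S$ of arms, then*
$$\mathbb E\sum_{i\in S}\theta_i\le C\,\frac{V^*}{T}\max\{1,\mathbb E|S|\}.$$
*Moreover, $U\le CV^*$.*

The proof is in Appendix A. In particular, the pull made at any given time in such an experiment has expected reward at most $C\rho$. This bounds the price of tightening the horizon.

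### A. Tightened Model

Fix a unit fraction $\varepsilon\le1/(2C)$, and set
$$H=\varepsilon^{-3},\qquad \xi=\varepsilon^8 .$$
A state is *high* if $m(s)\ge\rho/\varepsilon$. No initial state is high, since $Tm(s)\le V^*$ for such a state. An arm is *closed* once it reaches a high state or depth $T$, and it is *open* before that.

A pull of an open arm in state $s$, with next state $s'$, has the reward vector
$$R(s)=(r(s),g(s)),\qquad r(s)=\frac{m(s)}U,\qquad g(s)=\frac1\rho\,\mathbb E\bigl[m(s')\mathbf 1\{s'\text{ is high}\}\mid s\bigr].$$
A pull of a closed arm uses one unit of time and has $R=0$. The *mass* of a reward vector is the sum of its two entries. In the *tightened model*, a vector $R$ collected after $t$ earlier pulls pays $\langle w(t),R\rangle$, where
$$w(t)=\Bigl(\min\Bigl\{1,\frac{(T-t)^+}{\varepsilon T}\Bigr\},\ \frac{(T-1-t)^+}{T}\Bigr).$$
The first weight tightens the horizon. The second pays in advance for exploiting a high arm. Let $W(\pi)$ be the expected total payment.

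**Lemma 2.**

*(a) Any policy $\pi$ of the original model induces a policy of the tightened model, with the same pulls of open arms, whose payoff is at least $V(\pi)/U-O(\varepsilon)$.*

*(b) Let $\pi$ be a policy of the tightened model. Following $\pi$ until some arm becomes high, and then staying on that arm, earns at least $U(W(\pi)-O(\varepsilon))$ within $T$ pulls.*

*(c) For a policy of the tightened model with at most $2T$ pulls, the expected sum of $g$ is at most $C$, and the total mass $Z$ satisfies $\|Z\|_2\le4/\varepsilon$.*

The proof is in Appendix B.

The following comparison is used throughout. Couple two procedures, and let $Z$ be the total mass that the first collects before time $T$. Suppose that, outside an event of probability $p$, the second collects each of these reward vectors with a delay of at most $aT$. The weights lie in $[0,1]$, are nonincreasing, and have Lipschitz constant at most $1/(\varepsilon T)$. By the Cauchy–Schwarz inequality, the payoffs satisfy
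$$W_2\ge W_1-\|Z\|_2\bigl(\sqrt p+a/\varepsilon\bigr).\tag{1}$$
We call probabilities $O(\xi)$ and delays $O(\xi T)$ *negligible*. When $\|Z\|_2=O(H)$, they cost $O(\varepsilon)$.

## III. Reduction to Two Time Scales

A policy of the tightened model is *$(\ell,L)$-regular* if it pulls arms beyond depth $\ell$ only in *blocks* of $L$ consecutive pulls of one arm. We may assume that closed arms are pulled only inside blocks, and that no block or single pull starts at time $T$ or later.

The next result provides a nearly optimal regular policy in which $\ell/T$ is as small as we wish relative to $L/T$.

**Proposition 1.** *Let $\delta(\cdot)$ be a computable rational-valued function on the unit fractions $\gamma\le\xi$, with $0<\delta(\gamma)\le\gamma$. From $\varepsilon$ and $\delta(\cdot)$ one can compute unit fractions $\gamma_1,\dots,\gamma_J\le\xi$ and a number $T_0$ with the following property. In every instance with $T\ge T_0$, the integers*
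$$\ell_j=\lfloor\delta(\gamma_j)T\rfloor,\qquad L_j=\lceil\gamma_jT\rceil$$
*are positive, and for some $j$ there is an $(\ell_j,L_j)$-regular policy with payoff at least $V^*/U-O(\varepsilon)$.*

*Proof.* Put $\gamma_1=\xi$ and $\delta_j=\delta(\gamma_j)$, and choose unit fractions $\gamma_{j+1}\le\delta_j/4$. Let
$$U_0=\frac{8C}{\varepsilon^2\xi\delta_1^2},\qquad J=\Bigl\lceil\frac{(C+2)U_0}{\varepsilon\xi^2}\Bigr\rceil,\qquad T_0=\frac4{\xi\delta_J}.$$

*Case 1: $U\ge U_0$.* Here a short test estimates a parameter accurately. Write $\ell=\ell_1$ and $q=\lceil\xi\ell\rceil\le2\xi\ell$. Let $\pi$ be optimal in the original model, and let $S$ be the set of arms that it takes to depth $\ell-q$. Then $|S|\le2T/\ell$.

Let $m_i$ be the posterior mean of arm $i$ at depth $\ell$. Condition on the history at the moment when $i$ enters $S$. The mean square error of $m_i$ is at most that of the average of the next $q$ outcomes, and hence at most the conditional mean of $\theta_i/q$. By Lemma 1,
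$$\mathbb E\sum_{i\in S}(\theta_i-m_i)^2\le\frac{2CU}{\ell q}.$$
Since $\ell\ge\delta_1T/2$, it follows that
$$T\,\mathbb E\max_{i\in S}|\theta_i-m_i|\le\sqrt{\frac{8CU}{\xi\delta_1^2}}\le\varepsilon U,\tag{2}$$
where an empty maximum is zero. Let $N'$ be the number of pulls that $\pi$ makes beyond depth $\ell$. By (2), these pulls earn at most $\mathbb E[N'\max_{i\in S}m_i]+\varepsilon U$.

Modify $\pi$ as follows. When an arm reaches depth $\ell-q$, pull it at once to depth $\ell$ and store the outcomes for later use by $\pi$. Simulate all pulls beyond depth $\ell$ from the posterior, without making them. At the end, pull an arm of $S$ with largest $m_i$ exactly $N'$ times.

The simulated outcomes are conditionally independent of the parameters given the real ones. Hence the last phase earns $\mathbb E[N'\max_{i\in S}m_i]$, and the total is at least $V^*-\varepsilon U$. At most $(1+4\xi)T$ pulls are made, so truncation at $T$ costs $O(\xi U)$ by Lemma 1. Only the last phase goes beyond depth $\ell$. Apply Lemma 2(a) and complete the last block to obtain a regular policy.

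*Case 2: $U<U_0$.* Here successes are rare. Let $\pi$ be optimal in the tightened model, with at most $T$ pulls, all of open arms. Its payoff is at least $V^*/U-O(\varepsilon)$ and at most $1+C$.

Say that the $k$th pull of an arm lies in *band $j$* if $\ell_j<k\le\ell_j+L_j$. The bands are disjoint. Let $n_j$ be the number of pulls of $\pi$ in band $j$, and let $p_j$ be their total payment. For some $j$,
$$\mathbb E[n_j/T+p_j]\le(C+2)/J\le\varepsilon\xi^2/U_0.$$
An open arm succeeds with probability less than $U_0/(\varepsilon T)$. So, outside an event of negligible probability, every pull of $\pi$ in this band fails and $n_j\le\xi T$.

Now answer the requests of $\pi$ in the band by reporting failures, without pulling. When $\pi$ first asks to go beyond the band on an arm, make that arm's $L_j$ omitted pulls as one block, and stop if one of them succeeds. Serve all later requests for the arm by pulling whole blocks and storing the outcomes.

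The resulting policy is regular. On the event above, it reproduces every pull of $\pi$ outside the band. It makes fewer than $L_j$ extra pulls for each arm that crosses the band, so the delay is at most $n_j$. By (1) and Lemma 2(c), the loss is $\mathbb Ep_j+O(\varepsilon)=O(\varepsilon)$. ∎

## IV. Finite-State Model

Fix a unit fraction $\gamma\le\xi$. Put $D=1/\gamma$ and $L=\lceil\gamma T\rceil$, and let $1\le\ell\le\delta T$, where $\delta=\delta(\gamma)$ is defined in (3) below. At most $D$ blocks can start before time $T$.

### A. Quantization of the Long Scale

Let $R^L(s)$ be the expected sum of the reward vectors in a block from state $s$. Its first entry is at most $1/\varepsilon$ because $L\le T$. Its second is at most $1/\varepsilon$ because the posterior mean is a martingale.

Put $\alpha=\xi/D$. All states have the same *type of order* $0$. For $1\le k\le D$, the type of order $k$ of a state $s$ consists of:

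- the number $k$;
- the vector $R^L(s)$, rounded down to multiples of $\alpha$;
- an approximation, within total variation $\alpha$, of the law of the type of order $k-1$ after the block, taken from a fixed finite net of rational distributions.

The set $\mathsf Y$ of all possible types is finite and depends only on $\varepsilon$ and $\gamma$.

An arm that is open at depth $\ell$ is called a *token*. It receives its type of order $D$, and each block lowers the order by one. A *model token* earns the rounded reward and changes type according to the approximating law. Over $D$ blocks in total, real and model tokens can be coupled to have equal types, except with probability $D\alpha=\xi$. The rounding changes the total mass by at most $2\xi$.

We now fix the remaining constants:
$$A=\Bigl(\frac{4D|\mathsf Y|}{\xi^2}\Bigr)^2,\qquad B=A|\mathsf Y|+C,\qquad M=\frac{A|\mathsf Y|}\xi,$$
$$\beta=\frac{\xi}{M|\mathsf Y|},\qquad N=D+\frac{M|\mathsf Y|+1}\beta+1,\qquad \kappa=\frac\beta{3N}.$$
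Consider the tree of words of length less than $N$ over $\mathsf Y\cup\{0,1\}$, and let $\nu$ be its number of nodes. An *array* $x$ assigns a vector $x_u$ with $|\mathsf Y|+3$ entries to each node $u$. Let $\mathcal G$ be the set of arrays with entries in $\kappa\mathbb Z\cap[0,M]$. Finally, set
$$\eta=\frac{\xi\kappa^2}{16(M+1)(|\mathsf Y|+3)\nu^2|\mathcal G|},\qquad \delta=\frac{\xi^2\eta}{2B}.\tag{3}$$
None of these constants depends on the instance. We have $H\le M$ and $\eta\le\beta$. Since $T\ge1/\delta$, we also have $L\le2\xi T$ and $\beta T\ge1$.

### B. The Short Scale

A type $y$ is *abundant* if some family of local rules, with at most $2T$ expected pulls in total, produces at least $A$ expected tokens of type $y$ at depth $\ell$. Otherwise it is *scarce*. A linear program decides which case holds and finds the rules.

For an open state $s$ of depth less than $\ell$, imagine pulling the arm until it reaches depth $\ell$ or closes. We call this a *flush*. Let $e(s)$ be the probability that the flush produces a scarce token, plus its expected sum of $g$. The state is *hot* if $e(s)>\eta$, and *cold* otherwise.

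The *opening* flushes all arms whose initial states are hot. Let $R_0$ be its expected reward vector. It determines a random *stock* $\sigma$. The stock contains the scarce tokens found in the opening, up to $D$ of each type, together with $D$ tokens of each abundant type.

A *step* from a cold state pulls the arm once, and flushes it if the new state is hot. The arm *retires* unless the state after the first pull is cold. The step *emits* $y$ if it ends with a token of scarce type $y$. We use the following notation:

- $h_y(s)$ is the probability of emitting $y$, with $h_y=0$ for abundant types;
- $h(s)=\sum_yh_y(s)\le\eta$;
- $(\hat r(s),\hat g(s))$ is the expected reward vector of the step;
- $P(\cdot\mid s)$ is the law of the next state, cold or retired, given that nothing is emitted.

Put
$$a(s)=\bigl(1/T,\ \hat r(s),\ \hat g(s),\ (h_y(s))_{y\in\mathsf Y}\bigr).$$
On the *model clock*, the opening takes no time, a step takes one unit, and a block takes $L$ units.

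**Lemma 3.**

*(a) Under $P$, from any cold state until retirement, the expected sums of $1/T$, $\hat r$, $\hat g$ and $h$ are each at most $2\eta$.*

*(b) Consider a procedure consisting of the opening followed by steps and blocks that start before model time $T$. Halt it after any operation that brings the number of pulls in flushes above $\xi T$. Then it makes at most $2T$ pulls, and it is halted with probability at most $\xi$.*

The proof is in Appendix C.

We next separate the emissions from the arms that cause them. The *ticket model* starts with the initially cold arms and a stock of model tokens. It has three operations, each paid at its starting time:

1. A *step* on an arm in a cold state $s$ takes one unit of time, earns $(\hat r(s),\hat g(s))$, and collects $h_y(s)$ *tickets* of each type $y$. The arm moves according to $P$.
2. A *draw* of a scarce type $y$ takes no time. It adds a token of that type with probability $\beta$, independently of everything else.
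3. An *advance* of a token takes $L$ units of time and acts as a block on a model token.

For $c\ge0$, the *rules with margin $c$* are as follows. There are at most $D$ advances, each of an available token. The total mass is at most $H$. At most $M$ tickets of each type are collected. The $k$th draw of type $y$ is made only after at least $(k+c)\beta$ tickets of that type have been collected.

Two Poisson couplings connect tickets with emissions. Take an independent rate-one Poisson process on $(0,\infty)$ for each scarce type, and let a step from $s$ use the next $h_y(s)$ units of process $y$. Suppose that at most $M+1$ units of each process are used. We apply the fact that the Bernoulli and Poisson laws with mean $p$ are within total variation $p^2$ [20].

- **(P1)** Mark each emission by a uniform point in the interval that its step uses for that type. The marks can be coupled to coincide with the Poisson points. The failure probability is at most $\mathbb E\sum h(s)^2\le\eta(M+1)|\mathsf Y|=O(\xi)$.
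- **(P2)** Cut each half-line into intervals of length $\beta$. The Poisson processes can be coupled with processes in which each interval independently holds one uniform point with probability $\beta$, and no point otherwise. The failure probability is $O(\beta M|\mathsf Y|)=O(\xi)$.

### C. Linear Programming Formulation

A node of the tree represents a *round*, that is, a string of steps followed by a draw, an advance, or a pass. The outcome of that last operation selects the child. It is $0$ or $1$ for a draw, the new type for an advance, and $0$ for a pass.

Let $u^-$ denote the parent of $u$. For nodes $u$ and cold states $s$, consider nonnegative variables satisfying
$$\varphi(u,s)+\psi(u,s)=\psi(u^-,s)+\sum_{s'}\varphi(u,s')P(s\mid s').\tag{4}$$
At the root, $\psi(u^-,\cdot)$ is the indicator of the cold initial states.

These are the occupation measures of rules that treat each arm separately. In round $u$, an arm in state $s$ takes a step with probability $\varphi(u,s)/(\varphi(u,s)+\psi(u,s))$, and otherwise waits for the next round. Along the branch to $u$, it then steps from $s$ in that round with probability $\varphi(u,s)$, and ends the round in $s$ with probability $\psi(u,s)$.

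Let $\mathcal K$ be the polytope of arrays of the form
$$x_u=\sum_s\varphi(u,s)\,a(s),$$
where $(\varphi,\psi)$ satisfies (4).

A *plan* $(o,x)$ assigns to each node a final operation $o_u$ and a vector $x_u$, which is read as the sum of $a(s)$ over the steps of the round. Let $p_o(u)$ be the probability of reaching $u$. Let $t_u$ be $T$ times the sum of the first entries of $x$ along the path to $u$, including $u$, plus $L$ for each advance at a strict ancestor. The value of the plan is
$$F(o,x)=\sum_up_o(u)\,\bigl\langle w(t_u),\,R(x_u)+R(o_u)\bigr\rangle .$$
Here $R(x_u)$ consists of the two reward entries of $x_u$, and $R(o_u)$ is the reward vector of the final operation.

Let $F^*(\sigma)$ be the largest value of a plan such that:

- $x\in\mathcal G$;
- starting from the stock $\sigma$, the plan obeys the rules with margin $1$ on every branch of positive probability;
- $x$ is within $2\kappa$ of $\mathcal K$ in the maximum norm.

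The empty plan qualifies, so $0\le F^*(\sigma)\le H$. The value of the finite-state model is
$$W^*=\langle w(0),R_0\rangle+\mathbb E\,F^*(\sigma).$$

The numbers of stocks and of plans with $x\in\mathcal G$ depend only on $\varepsilon$ and $\gamma$. The third condition is a linear program. The types, the step data and the law of $\sigma$ are obtained by dynamic programming. Hence $W^*$, the optimal plans, and corresponding solutions of (4) can be computed in polynomial time, up to a factor depending only on $\varepsilon$ and $\gamma$.

## V. Approximation of the Bandit Problem

### A. Approximation of Optimal Value

Consider a policy of the ticket model that makes at most $T$ steps and obeys the rules with margin $2$. End a round at every draw or advance, and also whenever it contains $\lceil\beta T\rceil$ steps. There are at most $N$ rounds.

Let $\omega$ consist of the private randomness of the policy and one complete $P$-path for each arm. Given $\omega$, the policy is a deterministic function of the outcomes of its draws and advances. It therefore defines a plan $(o(\omega),X(\omega))$ on the whole tree. After the policy stops, or after an impossible outcome, we fill in empty rounds. All entries of $X$ lie in $[0,M]$.

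The next proposition says that the policy, although it observes all arms, can hardly produce an array that separate rules could not produce on average.

**Proposition 2.** *With probability at least $1-\xi$, the array obtained by rounding $X$ down to $\mathcal G$ is within $2\kappa$ of $\mathcal K$.*

*Proof.* Fix $x\in\mathcal G$ at distance more than $2\kappa$ from $\mathcal K$. By separation, there is a multiplier $\lambda$ with $\|\lambda\|_1=1$ such that
$$\langle\lambda,x\rangle>\Lambda+2\kappa,\qquad\Lambda:=\max_{x'\in\mathcal K}\langle\lambda,x'\rangle .$$
In particular, $\Lambda\le M$. If $X$ rounds to $x$, then $\langle\lambda,X\rangle>\Lambda+\kappa$.

The maximization defining $\Lambda$ splits over the arms. Its Bellman equation is
$$v(u,s)=\max\Bigl\{\sum_{u':\,u'^-=u}v(u',s),\ \ \langle\lambda_u,a(s)\rangle+\sum_{s'}P(s'\mid s)v(u,s')\Bigr\},\tag{5}$$
with $v=0$ for a retired arm. The values of the children add up because, in (4), every child inherits all of $\psi(u,\cdot)$. Thus $\Lambda$ is the sum of $v(\text{root},s)$ over the cold initial states. Never stepping gives $v\ge0$, and Lemma 3(a) gives $v\le2\eta$.

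Fix a node $u$, and run the policy with the outcomes forced to be the letters of $u$. Each step of this run still moves according to $P$, given its past. Let $\Phi_u$ and $\Phi_u'$ be the sums of $v(u,\cdot)$ over the arms at the start and at the end of round $u$.

For a step of that round from $s$ to $s'$, write $v=v(u,s)$ and $v'=v(u,s')$, and let $\bar v$ be the conditional mean of $v'$. Let $\Delta_u$ be the sum of the martingale differences $v'-\bar v$ over the round. By (5),
$$\Phi_u'+\langle\lambda_u,X_u\rangle\le\Phi_u+\Delta_u,\qquad\sum_{u':\,u'^-=u}\Phi_{u'}\le\Phi_u'.\tag{6}$$
Summing over the tree gives
$$\langle\lambda,X\rangle\le\Lambda+\sum_u\Delta_u.\tag{7}$$
Taking expectations in (6) along the path to $u$ shows that $\mathbb E\Phi_u$ and $\mathbb E\Phi_u'$ are at most $\Lambda+M\le2M$.

We now bound the variance. With sums taken over the steps of round $u$,
$$\mathbb E\Delta_u^2=\mathbb E\sum(v'^2-v^2)+\mathbb E\sum(v^2-\bar v^2).$$
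The first sum telescopes for each arm, so its mean is at most $2\eta\,\mathbb E\Phi_u'\le4\eta M$. The second sum is at most $4\eta\sum(v-\bar v)^+$. By (5), $(\bar v-v)^+\le|\langle\lambda_u,a(s)\rangle|$, and these bounds add up to at most $M$. Hence
$$\mathbb E\sum(v-\bar v)^+=\mathbb E(\Phi_u-\Phi_u')+\mathbb E\sum(\bar v-v)^+\le3M.$$
Therefore $\mathbb E\Delta_u^2\le16\eta M$.

By (7) and Chebyshev's inequality, $X$ rounds to $x$ with probability at most $16\eta M\nu^2/\kappa^2$. A union bound over $\mathcal G$, together with (3), completes the proof. ∎

**Theorem 2.** *Every $(\ell,L)$-regular policy $\pi$ satisfies $W(\pi)\le W^*+O(\varepsilon)$.*

*Proof.* *Step 1: passing to steps.* Perform the opening, and then serve the requests of $\pi$. A request whose outcome is already known is answered from storage. Any other request below depth $\ell$ concerns a cold state and triggers a step. Blocks are made as requested. Halt as in Lemma 3(b).

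On the model clock, each operation starts no later than $\pi$ makes any pull contained in it. Credit the whole reward of each operation at its start. Only the halting can lower the payoff, and it costs $O(\varepsilon)$ by (1).

Next, replace the reward vector of each operation by its conditional expectation at the start of the operation. The payoff is unchanged. Let $z_k$ and $z_k'$ be the old and new masses of operation $k$, with totals $Z$ and $Z'$. The partial sums $Z_k'$ are predictable, so the standard estimate for compensators gives
$$\mathbb EZ'^2\le2\,\mathbb E\sum_kz_k'Z_k'=2\,\mathbb E\sum_kz_kZ_k'\le2\|Z\|_2\|Z'\|_2 .$$
By Lemma 2(c), $\|Z'\|_2\le8/\varepsilon$. Stopping before the mass would exceed $H$ therefore costs at most $\mathbb E[Z';Z'>H]\le64\varepsilon$.

The expected sum of $h_y$ over the steps equals the expected number of emissions of $y$. This is at most $A$, by the definition of a scarce type. We also stop before any of these sums would exceed $M$. This happens with probability at most $A|\mathsf Y|/M=\xi$.

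*Step 2: passing to tickets.* Condition on the opening, which fixes $\sigma$, and simulate the rest of the procedure in the ticket model. Make the $k$th draw of type $y$ as soon as $(k+2)\beta$ tickets of that type have been collected. If the draw succeeds, place a uniform point in $((k+2)\beta,(k+3)\beta]$. The first three intervals remain empty, which for the Poisson processes has probability at least $1-3\beta|\mathsf Y|$. By (P2), these points can be coupled with Poisson points outside an event of negligible probability.

After each step, and the draws that it triggers, inspect the ticket intervals that the step used. If they contain a point of type $y$, report an emission of $y$ to the simulated procedure. Otherwise report the transition made under $P$. In both cases, sample the remaining details from their conditional law. By (P1), the reports have the correct joint law up to negligible total variation.

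Every reported emission is backed by a token from a draw that has already been made. Any other token that the procedure uses is available in the stock, since at most $D$ tokens are used. Simulate blocks by advances, using the coupling of Section IV-A, and stop if a coupling fails.

We obtain a ticket policy with at most $T$ steps that obeys the rules with margin $2$. Its payoff, averaged over the opening, is at least $W(\pi)-\langle w(0),R_0\rangle-O(\varepsilon)$.

*Step 3: passing to a plan.* Let $(o,X)$ be the random plan of this policy, and let $x$ be $X$ rounded down to $\mathcal G$. Rounding changes each sum along a branch by at most $N\kappa\le\beta$. Hence $(o,x)$ obeys the rules with margin $1$.

The steps of a round last at most $2\beta T$, and the outcomes of draws and advances are generated independently of $\omega$. So the payoff given $\omega$ is at most $F(o,x)+O(H\beta/\varepsilon)$. It is also at most $H$. By Proposition 2, $F(o,x)\le F^*(\sigma)$ with probability at least $1-\xi$. The ticket policy thus earns at most $F^*(\sigma)+O(\varepsilon)$. Averaging over the opening proves the theorem. ∎

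### B. Approximation of Optimal Policy

We now use the remaining margin to carry out a plan in the bandit.

**Theorem 3.** *From the optimal plans and their solutions of (4), one obtains an explicit policy of the tightened model with payoff at least $W^*-O(\varepsilon)$.*

*Proof.* Perform the opening. Take an optimal plan $(o,x)$ for the resulting stock, and a solution of (4) whose array is within $2\kappa$ of $x$.

*Step 1: running the plan in the ticket model.* In round $u$, run the rules given by (4) on all arms, with independent randomness, and then perform $o_u$. Drawing the $P$-paths and the randomness of the rules in advance defines an array $X$ on the whole tree.

Each entry of $X$ is a sum of independent nonnegative contributions $Y_i$, one per arm. By Lemma 3(a), the expected remainder of $Y_i$ from any step, including that step, is at most $2\eta$. Expanding the square gives $\mathbb EY_i^2\le4\eta\,\mathbb EY_i$. Each entry therefore has variance at most $4\eta(M+1)$. By Chebyshev's inequality and (3),
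$$\mathbb P\bigl(\|X-x\|_\infty\le3\kappa\bigr)\ge1-\xi .$$

Stop if an entry exceeds its target by more than $3\kappa$, or falls short of it by more than $3\kappa$ when the steps of its round end. Stop also at model time $T$. At the $k$th draw of a type, the number of tickets of that type is then at least
$$(k+1)\beta-3N\kappa=k\beta.\tag{8}$$
The total mass is at most $H+1$, and at most $M+1$ tickets of each type are collected. On the event $\|X-x\|_\infty\le3\kappa$, the conditional payoff is at least $F(o,X)\ge F(o,x)-O(H\beta/\varepsilon)$. The expected payoff is thus at least $F^*(\sigma)-O(\varepsilon)$.

*Step 2: using real steps.* Make the steps on the real arms, still using model tokens. When an arm emits from state $s$, set it aside. Continue with a simulated copy whose next state is drawn from $P(\cdot\mid s)$. Simulated copies move according to $P$ and have independently simulated emissions with probabilities $h_y$. In this way every step moves according to $P$, independently of its emission.

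Mark the emissions as in (P1). Declare the $k$th draw of type $y$ successful if $((k-1)\beta,k\beta]$ contains a mark of that type. By (8), this interval has been used completely before the draw. The decisions depend on the marks only through the draws. By (P1) and (P2), this procedure agrees with that of Step 1 outside an event of negligible probability.

The expected number of real emissions is at most $(M+1)|\mathsf Y|$. By Lemma 3(a), the simulated copies together have expected mass, and expected number of emissions, at most $4\eta(M+1)|\mathsf Y|=O(\xi)$. Discard their rewards, and stop if one of them emits. Every successful draw is now backed by its own real token.

Also halt as in Lemma 3(b). Crediting the actual rewards of the real steps in place of their conditional expectations leaves the payoff unchanged. With the opening included, the payoff is at least $W^*-O(\varepsilon)$. By Lemma 2(c), the total mass has $L^2$ norm $O(H)$.

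*Step 3: using real tokens.* It remains to supply the abundant tokens. Before anything else, carry out one search for each abundant type. In this search, each arm independently runs its local rule from the definition of abundance with probability $A^{-1/2}$.

The searches make at most $2T|\mathsf Y|A^{-1/2}\le\xi^2T$ expected pulls. The number of tokens that a search finds is a sum of independent indicators with mean at least $A^{1/2}\ge2D$. It is below $D$ with probability at most $4A^{-1/2}$. So, outside an event of negligible probability, the searches take at most $\xi T$ pulls and supply all abundant tokens of the stock.

Each search, and then the procedure of Step 2, reads the outcomes of every arm from the beginning. A pull that has already been made is replayed from storage, and its reward has already been collected. Thus the searches do not alter the law of the procedure of Step 2.

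Finally, carry out each advance as a block on a real token, and follow the branch given by its actual new type. Stop if the token is missing or if that outcome has probability zero in the model. Condition on the first $\ell$ outcomes of all arms and on everything done before the block. The new type then has a law within $\alpha$ of the model law. Hence the real policy can be coupled with the procedure of Step 2, with additional failure probability at most $\xi$.

A block that starts at real time $t$ pays, in conditional expectation, at least as much as its rounded reward vector would pay at time $t+L$. Outside the negligible events above, the delays due to searches, flushes and this shift are negligible. The theorem follows from (1). ∎

### C. Proof of Theorem 1

Apply Proposition 1 with the function $\delta(\cdot)$ of (3).

Suppose first that $T\ge T_0$. Solve the finite-state model for each of the $J$ pairs $(\ell_j,L_j)$, and choose one with largest $W^*$. By Proposition 1 and Theorems 2 and 3, the resulting policy has payoff at least $V^*/U-O(\varepsilon)$ in the tightened model.

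Suppose next that $T<T_0$. Use the types of Section IV-A with $\ell=0$, $L=1$, $D=T$ and $\alpha=\xi/T^2$. Every arm is then a token from the start, and at most $T$ tokens of each type need to be kept. The decision process of the model tokens has size bounded in terms of $\varepsilon$, and we solve it by backward induction. In either direction, the coupling with real tokens fails with probability at most $T\alpha$. The total mass is at most $2T/\varepsilon$, and rounding costs at most $2T\alpha$. So we again obtain a payoff of at least $V^*/U-O(\varepsilon)$.

In both cases, Lemma 2(b) gives a policy of the original model that makes at most $T$ pulls and earns at least
$$V^*-O(\varepsilon)U\ge(1-O(\varepsilon))V^*,$$
where the inequality uses Lemma 1. All enumerations have sizes that are computable from $\varepsilon$. All remaining computations are linear programs and dynamic programs over the listed states, with rational data. Rescaling $\varepsilon$ by an absolute constant completes the proof. ∎

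## VI. Conclusion

We have shown that the finite-horizon Bernoulli bandit with arbitrary independent priors can be approximated to any fixed relative accuracy in polynomial time. After a reduction to two time scales, the long scale was quantized and the short scale was replaced by a linear program. Duality gave the bound on the value, and tightened constraints gave an executable policy.

The guarantee concerns reward; it is not a relative approximation of Bayesian regret. Case 2 of Proposition 1 uses the fact that a pull without reward has only one possible outcome, so the general martingale bandits of [12] are not covered. We also do not know whether the running time can be made polynomial in $1/\varepsilon$.

## Appendix

### A. Proof of Lemma 1

By keeping each selected arm with probability $1/\max\{1,\mathbb E|S|\}$, we reduce to the case $\mathbb E|S|\le1$.

For each arm, take the induced local rule together with its decision whether to select the arm. If the rule asks for more than $T/4$ pulls, stop it and select the arm. This only enlarges the event of selection. By Markov's inequality, the selection probabilities now add up to at most $1+8=9$. The expected numbers of pulls add up to at most $2T$.

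Activate each arm independently with probability $1/34$, and run the active rules independently. Abort if the total number of pulls would exceed $T/2$. If exactly one arm is selected, spend all remaining pulls on it.

Fix an arm $i$. With probability at least $1-9/34-8/34=1/2$, the other rules select nothing and use at most $T/4$ pulls. This event is independent of arm $i$. If it occurs and $i$ is active and selected, then $i$ is pulled at least $T/2$ more times. Hence
$$V^*\ge\frac T2\cdot\frac1{34}\cdot\frac12\;\mathbb E\sum_{i\in S}\theta_i .$$

For the last claim, run local rules attaining $U$. Select arm $i$ with probability $N_i/T$, where $N_i$ is its number of pulls. Then $\mathbb E|S|\le1$ and
$$\mathbb E\sum_{i\in S}\theta_i=\frac1T\sum_i\mathbb E[\theta_iN_i]=\frac UT .$$
The first claim now gives $U\le CV^*$. ∎

### B. Proof of Lemma 2

(a) Simulate the outcomes of closed arms privately. If an arm enters a high state $s'$ by the pull at time $t$, its later pulls earn at most $(T-1-t)m(s')$ in conditional expectation. The second weight pays for this. The first weight is below one at no more than $\varepsilon T$ of the times $0,\dots,T-1$. Each of these times contributes at most $C\rho$ to $V(\pi)$, by Lemma 1. The loss is at most $C\varepsilon$.

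For (b) and (c) we need two facts. First, consider a policy with at most $2T$ pulls, and let $S$ be the set of arms that become high. Then $\mathbb E\sum_{i\in S}\theta_i\ge(\rho/\varepsilon)\mathbb E|S|$. Since $1/\varepsilon>C$, Lemma 1 forces $\mathbb E|S|\le1$. It then gives
$$\mathbb E|S|\le C\varepsilon,\qquad\mathbb E\sum g=\frac1\rho\,\mathbb E\sum_{i\in S}\theta_i\le C.\tag{9}$$

Second, let $F_i,G_i\ge0$ be functions of the observations of arm $i$. Let $\bar F$ and $\bar G$ be the suprema of $\mathbb E\sum_iF_i$ and $\mathbb E\sum_iG_i$ over policies with at most $T'$ pulls. Every such policy satisfies
$$\mathbb E\sum_{i\ne j}F_iG_j\le4\bar F\bar G.\tag{10}$$

To see this, split the arms into two sets, and give each set its own budget of $T'$ pulls. Consider the optimal conditional expectation of the final sum of the $F_i$ over the first set, and that of the $G_j$ over the second. A pull changes only one of these two quantities, and does not increase it in conditional expectation. Their product is therefore a supermartingale. It starts at no more than $\bar F\bar G$, and it dominates the product of the two current sums. Averaging over a uniformly random split proves (10).

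(b) Replace $g(s)$ by its realized version $m(s')\mathbf 1\{s'\text{ is high}\}/\rho$. This does not change the payoff. The real policy earns in expectation at least $U$ times the payments up to and including the first pull that produces a high state. All later payments come from other arms.

Apply (10) with $T'=T$, with $F_i=\mathbf 1\{i\in S\}$, and with $G_j$ the realized mass of arm $j$. By (9), the later payments have mean at most $4C\varepsilon(1+C)=O(\varepsilon)$.

(c) The first claim is contained in (9). The sum of $r$ is at most $2/\varepsilon$.

Let $Z_i$ be the sum of $g$ over the pulls of arm $i$. The posterior mean is a martingale, so the expected remainder of $Z_i$ from an open state $s$ is at most $m(s)/\rho<1/\varepsilon$. Hence $\mathbb EZ_i^2\le(2/\varepsilon)\mathbb EZ_i$. By (9) and (10),
$$\mathbb E\Bigl(\sum_iZ_i\Bigr)^2\le\frac{2C}\varepsilon+4C^2\le\frac2{\varepsilon^2}.$$
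The triangle inequality gives $\|Z\|_2\le4/\varepsilon$. ∎

### C. Proof of Lemma 3

(a) Put $e=0$ for a retired arm. For a cold state,
$$e=h+\hat g+(1-h)Pe,\qquad Pe\le\eta .$$
Thus $(1-\eta)h+\hat g\le e-Pe$. Summing along the $P$-chain shows that the expected total of $h+\hat g$ is at most $\eta/(1-\eta)\le2\eta$.

Let $e'(s)$ be the expected sum of $r$ in a flush from $s$, so that $e'\le\delta/\varepsilon\le\eta$. We have $e'=\hat r+(1-h)Pe'$, and hence $\hat r\le e'-Pe'+\eta h$. The expected total of $\hat r$ is therefore at most $\eta+2\eta^2\le2\eta$. Finally, an arm makes at most $\ell\le\eta T$ steps.

(b) For any policy with at most $2T$ pulls, the expected number of scarce tokens produced, plus the expected sum of $g$, is at most $B$. This follows from the definition of a scarce type and from Lemma 2(c). Every flush of a hot state contributes more than $\eta$ to this quantity in conditional expectation.

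If more than $B/\eta$ arms were initially hot, flushing $\lfloor B/\eta\rfloor+1$ of them would take at most $2B\ell/\eta\le\xi^2T$ pulls and would violate this bound. So the opening takes at most $\xi^2T$ pulls.

The halted procedure makes at most $T+L+\xi T+\ell\le2T$ pulls. It therefore makes at most $B/\eta$ flushes in expectation, and these use at most $\xi^2T$ expected pulls. By Markov's inequality, it is halted with probability at most $\xi$. ∎
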